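\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newcommand{\tO}{\tilde O}
\newcommand{\SQ}{\mathrm{SQ}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\hdr}[1]{\medskip\noindent\textbf{#1:}}

\title{Every Network Admits Compact Hop-Constrained Oblivious Routing with Polylogarithmic Overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fast distributed algorithms for minimum spanning tree, minimum cut and shortest paths depend on routing many messages over paths that are both short and uncongested. This paper shows that every network has small routing tables that find such paths, and that the network can compute these tables itself.

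For every hop bound $h$, we construct an oblivious routing with labels of $O(\log^3 n)$ bits and a table of $\tO(\deg v)$ bits at each node $v$. Its paths have $\tO(h)$ hops, and on every demand its congestion is within a polylogarithmic factor of the best $h$-hop routing. The construction takes $\tO(h+n^{1/\log\log n})$ rounds of CONGEST. The earlier compact scheme of Haeupler, R\"acke and Ghaffari [STOC'22] loses $n^{o(1)}$ factors and takes $\mathrm{poly}(h)\,n^{o(1)}$ rounds. To our knowledge, even the existence of tables with polylogarithmic guarantees is new.

As a consequence, after a single input-independent set-up of $n^{o(1)}$ rounds, every network solves every instance of the problems above in a number of rounds within a polylogarithmic factor of its own universal lower bound. This was previously known only when all nodes are given the entire topology.
\end{abstract}

\section{Introduction}

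On worst-case networks with $n$ nodes and diameter $D$, minimum spanning tree (MST) and related problems take $\tilde\Theta(D+\sqrt n)$ rounds in the CONGEST model.\footnote{The notations $\tO$, $\tilde\Omega$ and $\tilde\Theta$ suppress factors polylogarithmic in $n$. Logarithms are binary, and $n$ is assumed to be large.} Many networks are much faster. Haeupler, Li and Zuzic \cite{HLZ18} obtained $\tO(D^2)$ rounds on all networks that exclude a fixed minor, and Ghaffari and Haeupler \cite{GH21} improved this to $\tO(D)$. Behind such results lies a question of Garay, Kutten and Peleg \cite{GKP98}: can one algorithm be as fast as possible on \emph{every} network?

Haeupler, Wajc and Zuzic \cite{HWZ21} identified what ``as fast as possible'' means. Each network $G$ has a \textbf{shortcut quality} $\SQ(G)$, and these problems need $\tilde\Omega(\SQ(G))$ rounds on $G$. They also matched this bound, provided that every node knows all of $G$. The nodes use this knowledge to compute a \textbf{hop-constrained oblivious routing}: a rule for choosing a short random path between any two nodes, independently of all other traffic, with near-optimal congestion on every demand.

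For such a routing to replace knowledge of the topology, it should meet three criteria. It should lose only \emph{polylogarithmic} factors. It should be \emph{compact}, so that a node stores little more than its list of neighbors. And the network should be able to \emph{compute it quickly}. The routing of Ghaffari, Haeupler and Zuzic \cite{GHZ21} meets the first criterion, but it is centralized and is not known to be compact. The routing of Haeupler, R\"acke and Ghaffari \cite{HRG22} is compact and distributed, but it loses $n^{o(1)}$ factors and its construction time is polynomial in the hop bound.

This paper gives a routing that meets all three criteria, with a construction time that is near-linear in the hop bound plus an additive $n^{o(1)}$. It follows that $n^{o(1)}$ rounds of preprocessing, done once, are as useful for these optimization problems as knowing the whole topology. We do not make the preprocessing polylogarithmic. Doing so would solve an open problem of Ghaffari and Li \cite{GL18} about routing in expanders.

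The rest of this section states the results and the tools we cite. Section~\ref{sec:main} builds the routing in three stages and then derives the applications. Two self-contained lemmas are proved in the appendices.

\subsection{Outline of the Proof}

A \emph{demand} assigns a nonnegative amount of traffic to each ordered pair of nodes. If it is supported on pairs at distance at most $h$, let $\opt_h$ be the least congestion with which it can be routed fractionally on paths of at most $h$ hops.

\begin{theorem}[Main Theorem]\label{thm:main}
For every network and every $1\le h\le n^{O(1)}$, a randomized CONGEST algorithm with $\tO(h+n^{1/\log\log n})$ rounds gives each node $v$ a label of $O(\log^3 n)$ bits and a table of $\tO(\deg v)$ bits. With high probability, they have the following properties.
\begin{enumerate}
\item[(i)] If $s$ and $t$ are at distance at most $h$ and $s$ is given the label of $t$, then the tables forward a packet from $s$ to $t$ in $\tO(h)$ hops. The packet uses a header of $\tO(1)$ bits and private randomness.
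\item[(ii)] For every demand supported on such pairs, the expected traffic on each edge is $\tO(1)\cdot\opt_h$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:opt}
There is a set-up algorithm with $\tO(n^{1/\log\log n})$ rounds, run once and before any input is known, after which the following holds on every network $G$. Each instance of part-wise aggregation, MST, exact minimum cut, or $(1+\varepsilon)$-approximate undirected single-source shortest paths for constant $\varepsilon>0$, is solved in $\tO(\SQ(G))$ rounds with high probability. Shortcuts of quality $\tO(\SQ(G))$ are constructed in the same time.
\end{corollary}

The main obstacle is that losses multiply across the levels of a hierarchy. In a hierarchy of hop-constrained expanders, a packet climbs from each level to the next and drifts away from its source as it does so. The next level must then handle a longer hop bound. Only a few levels are affordable, and with few levels the congestion suffers by a factor $n^{o(1)}$. We use $O(\log n)$ levels and make the losses add.

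First, we build \emph{levels} from the bottom up. Each level partitions the network into regions and gives each region a router, which is a small virtual network embedded in $G$. All levels use the same hop bound and are computed directly in $G$. Their regions are not nested, and they do not yet yield an oblivious routing.

Second, we pass through the levels from the top down and extract a tree of nested \emph{districts}. Each district is joined to its parent by about as many short paths as the traffic that can leave it. Each step adds $\tO(h)$ to the lengths of these paths and multiplies their congestion by only $1+1/\Theta(\log n)$, up to an additive term. The result is a hop-constrained analogue of R\"acke's tree \cite{Rac02}.

Third, we sample a few of the connecting paths and store them in the tables.

Both of the first two stages use \emph{fair flows}. These are short flows that come with node potentials, and that half-saturate \emph{each} edge across which the potential drops steeply. We compute them in a number of rounds near-linear in their length.

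\subsection{Related Work}

Oblivious routing goes back to Valiant and Brebner \cite{VB81}. Without a hop bound, R\"acke \cite{Rac02} achieved polylogarithmic congestion on all graphs, and R\"acke and Schmid \cite{RS19} did so with compact tables. The logarithmic factors of the centralized hop-constrained routing \cite{GHZ21} were recently improved in \cite{Trees26}. For unknown topologies, \cite{HRG22} gives MST in $\mathrm{poly}(\SQ(G))\,n^{o(1)}$ rounds. The distributed $h$-hop flow algorithm of Haeupler, Hershkowitz and Saranurak \cite{HHS23} takes $\tO(h^{17})$ rounds. In the parallel setting, low-step emulators \cite{HHLRS24} remove the dependence on $h$ at an $n^{\varepsilon}$ cost.

Several of our steps adapt earlier ideas. The levels are built by a cut-matching game \cite{KRV09} with the entropy potential of \cite{KKOV07}, and with an expander decomposition as the cut player, as in \cite{HHG25}. Building non-nested levels from the bottom up follows Li, Rao and Wang \cite{LRW25}. The top-down step is a hop-constrained version of a splitting step of R\"acke, Shah and T\"aubig \cite{RST14}. Dropping some nodes and repeating the construction comes from \cite{GHZ21}. Fair flows are a hop-constrained version of the fair cuts of \cite{LNPS23}; we compute them with Sherman's regularizer \cite{She17} and implicit proximal steps in the style of Nemirovski \cite{Nem04}. The routers are embedded by splicing random walks in nested blocks, following \cite{GKS17,GL18}.

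\subsection{Preliminaries}

\subsubsection{CONGEST model and shortcuts}

The network is a connected simple graph $G=(V,E)$. Nodes know $n$ and have unique $O(\log n)$-bit identifiers. In each round, $O(\log n)$ bits can be sent over each edge, and local computation is free. An \emph{arc} is an edge with a direction. ``With high probability'' (w.h.p.) means with probability $1-n^{-c}$ for any desired constant $c$.

\begin{definition}[Shortcut quality \cite{GH16,HWZ21}]
A shortcut for disjoint connected parts $P_1,\dots,P_k\subseteq V$ is a list of edge sets $H_1,\dots,H_k$. It has quality $c+d$ if each edge lies in at most $c$ of the sets and any two nodes of $P_i$ are at distance at most $d$ in $G[P_i]+H_i$. The number $\SQ(G)$ is the least $q$ such that every family of parts has a shortcut of quality at most $q$. In \textbf{part-wise aggregation}, each node must learn an aggregate, such as the minimum, of the values held in its part.
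\end{definition}

The single part $V$ shows that $\SQ(G)\ge D$.

\subsubsection{Short walks}

A walk is \textbf{short} if it is a concatenation of $\tO(1)$ simple paths with $\tO(h)$ edges each. In particular, it uses each edge $\tO(1)$ times. The \emph{congestion} of a family of walks is the largest number of traversals of one edge. A packet can record its walk by leaving forward and backward pointers, so that the walk can be reused in both directions.

\begin{fact}[Random delays \cite{LMR94}]\label{fact:delay}
Suppose that packets of $\tO(1)$ bits follow independent short walks, fixed or random, and that each edge is traversed at most $c$ times in expectation. Then w.h.p.\ the congestion is $\tO(c+1)$, and all packets finish in $\tO(c+h)$ rounds.
\end{fact}

Indeed, let each packet wait a uniformly random number of steps up to $c+h$ and then cross one edge per step. By a Chernoff bound, $O(\log n)$ packets use any one edge in any one step.

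\subsubsection{Decompositions}

\begin{theorem}[Padded decomposition \cite{MPX13,MPVX15}]\label{thm:pad}
For $0<\theta<1$, a graph can be partitioned in $O(h\log n/\theta)$ rounds into connected clusters with spanning trees of depth $O(h\log n/\theta)$, such that for each node the ball of radius $h$ around it lies in its cluster with probability at least $1-\theta$.
\end{theorem}

A node learns whether its ball lies in its cluster after $h$ more rounds.

\begin{theorem}[{\cite[Theorem 1.5]{CS20}}]\label{thm:cs}
For $0<\epsilon<1$, in $\mathrm{poly}(1/\epsilon,\log n)$ rounds one can w.h.p.\ remove at most an $\epsilon$ fraction of the edges of a graph so that each remaining component that has an edge has conductance at least $\phi=1/\mathrm{poly}(1/\epsilon,\log n)$.
\end{theorem}

We apply Theorem~\ref{thm:cs} to virtual graphs, padded with isolated vertices to a common size $n^{O(1)}$. In a component of conductance $\phi$, the lazy random walk comes within total variation distance $n^{-c}$ of its stationary distribution in $O(\phi^{-2}\log n)$ steps \cite{JS89}.

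\section{Hop-Constrained Routing in Every Network}\label{sec:main}

\subsection{Parts of the Proof}\label{sec:parts}

We build $O(\log n)$ independent \emph{copies} of one structure. Each copy \textbf{drops} some nodes and serves only pairs of nodes that it has \textbf{kept}. Let $C$ be a large constant, and set
\[
\Lambda=\lceil 2\log n\rceil,\qquad \theta=\frac1{C\log^2 n},\qquad \kappa=\frac4\theta,\qquad b=\lceil n^{1/\log\log n}\rceil,\qquad \beta=2\lceil b\log^2n\rceil .
\]

A copy begins by applying Theorem~\ref{thm:pad} and dropping every node whose ball is not inside its cluster. All paths of at most $h$ hops from a kept node then stay in one cluster. We treat each cluster as a separate network, and we increase $h$ by a polylogarithmic factor so that it bounds the cluster diameters. This cannot increase $\opt_h$. Thus, \emph{until the copies are combined in Section~\ref{sec:tables}, we assume $D\le h$}. We fix a BFS tree $\mathcal T$, put $H=\kappa h$, and continue to write $n$ for the original number of nodes.

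\begin{definition}[Posts and fences]
A \textbf{post} is a token placed on an arc. It \emph{sits} at the tail of the arc and has \emph{weight} $1/h$. We write $\|B\|=|B|/h$ for the weight of a set $B$ of posts. The set $B$ \textbf{fences} $S\subseteq V$ if the following holds. Every path of at most $h$ arcs that starts at a kept node of $S$, and whose last arc is its first arc leaving $S$, carries at least $h$ posts of $B$.
\end{definition}

Only posts that sit in $S$ matter for fencing $S$. If $B$ fences two sets, then it fences their intersection. Dropping more nodes preserves fences.

\begin{definition}[Routers and load]
A \textbf{router} consists of virtual nodes $0,\dots,N-1$, called \textbf{hubs}, each hosted at a node of $G$. For each hub $x$ and each $j\ge0$ with $2^j<N$, it has a recorded short walk from $x$ to $x+2^j \bmod N$, called a \textbf{chord}.

Suppose that some posts each have a random walk leading to a hub. The \textbf{load} of this family is the maximum, over all edges and hubs, of the expected weight of posts that traverse the edge (with multiplicity) or end at the hub.
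\end{definition}

The two main components of the proof are the following theorems.

\begin{theorem}[Levels]\label{thm:levels}
In $\tO(h+\beta)$ rounds one can w.h.p.\ compute partitions $\mathcal R_0,\dots,\mathcal R_\Lambda$ of $V$ into \textbf{regions}, with $\mathcal R_\Lambda=\{V\}$, and disjoint sets of posts $F_0,\dots,F_\Lambda$ as follows. Let $\mathcal R_{-1}$ be the partition into single nodes.
\begin{enumerate}
\item[(a)] For $-1\le i<\Lambda$, the set $F_{i+1}\cup\dots\cup F_\Lambda$ fences every region of $\mathcal R_i$.
\item[(b)] Each region of $\mathcal R_i$ that contains a post of $F_i$ has a router. Each post of $F_i$ has a simple path of at most $2h$ edges, its \textbf{stem}, to a hub of that router. The stems of one level have load at most $2$.
\item[(c)] All chords together have congestion $\tO(1)$. A node $v$ hosts $\tO(\deg v)$ hubs, and the posts on any one arc have weight $\tO(1)$.
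\end{enumerate}
Each node is dropped with probability $O(\Lambda^2\theta)$.
\end{theorem}

\begin{theorem}[Districts]\label{thm:districts}
In $\tO(h)$ further rounds one can compute a rooted tree of depth at most $\Lambda+1$, whose vertices are sets of nodes called \textbf{districts}, as follows.
\begin{enumerate}
\item[(a)] The root is $V$, the leaves are the single nodes, and the children of a district partition it. Each district has a spanning tree of depth $\tO(h)$. Each non-leaf district is associated with a region, and uses the router of that region.
\item[(b)] Each non-root district $K$ has a set $\partial K$ of posts that sit in $K$ and fence $K$. The posts on any one arc have weight $\tO(1)$.
\item[(c)] Each post of $\partial K$ has two random short walks, which a packet can sample as it travels. The \textbf{inner} walk leads to a hub of the router of $K$, and is omitted if $K$ is a leaf. The \textbf{outer} walk leads to a hub of the router of the parent of $K$. All these walks together have load $\tO(1)$.
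\end{enumerate}
Each node is dropped with probability $O(\Lambda\theta)$.
\end{theorem}

Different districts may share a router. If a region has no router, then no walk leads to it and it is never needed.

\subsection{Fair Flows}

Take a subgraph of $G$ and give both arcs of each edge capacity $1$. Add a source $\top$ and a sink $\bot$. A node may have an arc from $\top$ and an arc to $\bot$, with capacities between $n^{-O(1)}$ and $n^{O(1)}$. Write $u_a$ for the capacity of arc $a$. A \emph{potential} is a function $y$ with values in $[0,1]$ such that $y_\top=1$ and $y_\bot=0$. The \emph{drop} of an arc $a=(v,w)$ is $\Delta_a=y_v-y_w$, and $a$ is \textbf{steep} if $\Delta_a\ge 2/H$.

\begin{lemma}[Fair flows]\label{lem:fair}
In $\tO(H)$ rounds one can deterministically compute a potential and a feasible $\top$--$\bot$ flow $\nu$ such that
\begin{enumerate}
\item[(i)] $\nu_a>0$ only if $\Delta_a\ge 1/H$, and
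\item[(ii)] $\nu_a\ge u_a/2$ for every steep arc $a$.
\end{enumerate}
The nodes know their potentials exactly, and the flow on their arcs up to a factor $1\pm n^{-c}$.
\end{lemma}

The proof is in Appendix~\ref{app:fair}. Since $\nu$ is acyclic, leaving each node along an arc chosen in proportion to its flow defines a measure on $\top$--$\bot$ paths, which we also call $\nu$. Each of these paths is simple and has at most $H$ arcs, and its drops sum to $1$. Hence $\sum_a\nu_a\Delta_a$ equals the value of the flow. A packet at an arc $a$ can sample a $\nu$-random path through $a$, by walking forward to $\bot$ or backward to $\top$. The rounding of $\nu$ changes the probability of any path by a factor $1+o(1)$, for which the constants below leave room.

Given a fair flow in $G[S]$, we \textbf{cut} $S$ as follows. Place $\lfloor H|\Delta_a|/2\rfloor$ new posts on every arc $a$ of $G[S]$, and call the set of these posts $X$. Draw a threshold $\tau$ uniformly from a fine grid in $[1/4,3/4]$ and broadcast it on $\mathcal T$. Let $S^+=\{v\in S:y_v>\tau\}$ and $S^-=S\setminus S^+$. Drop every node with $|y_v-\tau|<\theta$. Each node is dropped with probability $O(\theta)$.

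\begin{lemma}\label{lem:cut}
(a) If an edge carries posts of $X$, then its downhill arc $a$ is steep, and the posts of $X$ on its two arcs have total weight at most $2\kappa\nu_a\Delta_a$.
(b) If $B$ fences $S$, then $B\cup X$ fences $S^+$ and $S^-$.
\end{lemma}
\begin{proof}
(a) A post requires $H\Delta_a/2\ge1$, so $a$ is steep and $\nu_a\ge1/2$. The weight is at most $H\Delta_a/h=\kappa\Delta_a\le2\kappa\nu_a\Delta_a$.

(b) Consider a path as in the definition of a fence, for $S^+$ or for $S^-$. If its last arc leaves $S$, then it carries $h$ posts of $B$. Otherwise it lies in $G[S]$ and its ends are on opposite sides of $\tau$. Its first node is kept, so the absolute values of its drops sum to at least $\theta$. It therefore carries at least $H\theta/2-h=h$ posts of $X$.
\end{proof}

\subsection{Building the Levels}

The routers come from the next lemma, which is proved in Appendix~\ref{app:routers}.

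\begin{lemma}[Routers]\label{lem:routers}
Let $T$ and $1/\epsilon$ be $\tO(1)$. Let $W$ be a loopless multigraph on $N\le n^2$ hubs with maximum degree at most $2T\beta$, whose edges are recorded short walks with congestion $\tO(\beta)$. In $\tO(h+\beta)$ rounds one can w.h.p.\ partition the hubs into \textbf{clusters}, so that at most $\epsilon\beta N$ edges of $W$ join different clusters, and make each cluster a router. The chords have total congestion $\tO(1)$, and each hub learns a $\Lambda$-bit name of its cluster.
\end{lemma}

We will add edges to $W$ in rounds. The following lemma bounds the number of rounds.

\begin{lemma}\label{lem:entropy}
Let $E_1,\dots,E_T$ be multigraphs of maximum degree at most $2\beta$ on $N$ hubs, each with at least $4\epsilon\beta N$ edges. Suppose that for every $t$ there is a partition of the hubs that is crossed by all edges of $E_t$, and by at most $\epsilon\beta N$ edges of $E_1\cup\dots\cup E_{t-1}$. Then $T\le(\ln N)/\epsilon$.
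\end{lemma}
\begin{proof}
Let $M_t=I-L_t/(4\beta)$, where $L_t$ is the Laplacian of $E_t$. This matrix is doubly stochastic. Let $p^t_x$ be row $x$ of $M_t\cdots M_1$, and let $\Phi_t=\sum_x\Ent(p^t_x)$ be the sum of the entropies of the rows. Then $0\le\Phi_t\le N\ln N$.

Fix $t$ and its partition, and write $p_x=p^{t-1}_x$. Let $\ell_x$ be the mass of $p_x$ outside the class of $x$. Put one unit of mass on every hub and apply $M_{t-1},\dots,M_1$. Each hub keeps one unit throughout, and each edge carries $1/(4\beta)$ in each direction. Hence $\sum_x\ell_x\le\epsilon N/2$.

The row $p^t_x$ is an average of $2\beta$ vectors: one vector $(p_x+p_z)/2$ for each edge $xz$ of $E_t$, and copies of $p_x$. Let $\delta_{xz}$ be the total variation distance between $p_x$ and $p_z$. Concavity of entropy and Pinsker's inequality give
\[
\Phi_t-\Phi_{t-1}\ \ge\ \frac1{2\beta}\sum_{xz\in E_t}\Big(2\,\Ent\Big(\frac{p_x+p_z}2\Big)-\Ent(p_x)-\Ent(p_z)\Big)\ \ge\ \frac1{2\beta}\sum_{xz\in E_t}\delta_{xz}^2 .
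\]
The ends of such an edge lie in different classes, so $\delta_{xz}\ge1-\ell_x-\ell_z$ and $\delta_{xz}^2\ge1-2\ell_x-2\ell_z$. Thus $\Phi_t-\Phi_{t-1}\ge|E_t|/(2\beta)-2\sum_x\ell_x\ge\epsilon N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:levels}]
Let $A_0$ consist of $h$ posts on every arc. It fences every single node, and $\|A_0\|\le n^2$. Level $i$ receives a set $A_i$ and declares some of its posts \emph{live}. These form $F_i$. It passes on a set $A_{i+1}$ that contains all other posts of $A_i$, fences the regions of $\mathcal R_i$, and satisfies $\|A_{i+1}\|\le\|A_i\|/2$.

If $\|A_i\|\le1$, we use the single region $V$ and a single hub at the root of $\mathcal T$. All posts are live, their stems are tree paths, and $A_{i+1}=\emptyset$. This case applies at level $\Lambda$. So every post of $A_{i+1}$ is live at some level above $i$, and (a) follows. It remains to build a level from $A=A_i$ when $\|A\|>1$.

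\hdr{Hubs} Number the posts in a depth-first order of $\mathcal T$, and divide them into consecutive groups of $h$; the last group may be smaller. Each group gets a hub, hosted at the node of its first post. There are $N\le2\|A\|$ hubs. The stem of a post is the path in $\mathcal T$ to its hub. The posts below a tree edge form an interval of numbers, so the stems crossing that edge belong to at most two hubs. Hence the stems have load at most $2$. The same intervals let packets move between hubs and posts.

\hdr{One Round} Let $\epsilon=1/(96\kappa\Lambda)$ and $T=\lceil(\ln N)/\epsilon\rceil+1$. Start with an empty multigraph $W$ on the hubs. In each round, apply Lemma~\ref{lem:routers} to $W$, and tell each post the name of the cluster of its hub.

For each $j=1,\dots,\Lambda$, call a post a \emph{source post} if bit $j$ of this name is $1$, and a \emph{sink post} otherwise. Compute a fair flow in $G$ in which the arc from $\top$ to a node has capacity equal to the weight of the source posts sitting there, and likewise for $\bot$ and sink posts. Let $y^j$ be the potential and $\val_j$ the value of the flow.

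A post at $v$ is live if, for every $j$, it has $y^j_v>3/4$ when it is a source post and $y^j_v<1/4$ when it is a sink post. If a post fails for $j$, then its arc from $\top$ or to $\bot$ is steep. So the posts that fail for $j$ have weight at most $4\val_j$. Let $A'$ consist of the posts that are not live, together with the new posts obtained by cutting $V$ with each of the $\Lambda$ flows. By Lemma~\ref{lem:cut}(a),
\[
\|A'\|\le(4+2\kappa)\sum_j\val_j\le3\kappa\sum_j\val_j .
\]
We compute $\|A'\|$ on $\mathcal T$. Thresholds are drawn, and nodes dropped, only in the last round.

\hdr{The Last Round} If $\|A'\|\le\|A\|/2$, we stop and set $A_{i+1}=A'$. Draw the thresholds $\tau_j$. Two nodes are in the same region if they are on the same side of $\tau_j$ for every $j$. By Lemma~\ref{lem:cut}(b), $A'$ fences every region. For a live post at $v$, the string of bits $[y^j_v>\tau_j]$ is the name of its cluster. Hence all live posts of a region have their hubs in one cluster, which is the router of that region.

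\hdr{The Other Rounds} Otherwise some $j$ has $\val_j\ge\|A\|/(6\kappa\Lambda)\ge8\epsilon N$. For each $j$, every hub whose name has bit $j$ equal to $1$ makes $\beta$ independent trials. A trial picks each post of the hub with probability $1/h$ and walks along the stem to that post. It continues with probability $\nu_a/u_a$, where $a$ is the arc from $\top$ at that node. It then follows the flow forward, picks a uniformly random sink post at the last node, and follows the stem of that post to a hub. This short walk is a candidate edge for $W$.

The expected number of candidates is $\beta\val_j$. In expectation, a hub receives at most $\beta$ of them and an edge of $G$ is traversed $O(\beta)$ times. By Chernoff bounds, w.h.p.\ the largest of the $\Lambda$ candidate sets has at least $4\epsilon\beta N$ edges, maximum degree at most $2\beta$, and congestion $\tO(\beta)$. All its edges join different clusters. We add it to $W$.

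By Lemma~\ref{lem:entropy}, the last round comes within $T=\tO(1)$ rounds. Each takes $\tO(h+\beta)$ time by Fact~\ref{fact:delay} and Lemmas~\ref{lem:fair} and~\ref{lem:routers}. A level adds weight at most $\Lambda\kappa$ to each arc, which gives the bounds on posts and hubs in (c). There are at most $\Lambda^2$ thresholds in total, which gives the bound on dropping.
\end{proof}

\subsection{From Levels to Districts}

\begin{proof}[Proof of Theorem~\ref{thm:districts}]
We process the levels $i=\Lambda,\dots,0$. After step $i$ we maintain the following.
\begin{itemize}
\item A partition of $V$ into \emph{pieces} that refines $\mathcal R_{i-1}$. The \emph{home} of a piece is the most recently created district that contains it.
\item A set of posts $B_i\supseteq F_i\cup\dots\cup F_\Lambda$ that fences every piece.
\item For each post of $B_i$, a random walk to a hub of the router of the home of its piece. We call it the \emph{uplink} of the post. Let $\lambda_i$ be the load of the uplinks.
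\end{itemize}
Step $\Lambda$ creates the root $V$, associated with the region of $\mathcal R_\Lambda$. The pieces are the regions of $\mathcal R_{\Lambda-1}$, we set $B_\Lambda=F_\Lambda$, and the uplinks are the stems. Thus $\lambda_\Lambda\le2$.

\hdr{Splitting a Piece} In step $i<\Lambda$, all pieces $S$ are processed in parallel. Call the posts of $B_{i+1}$ \emph{old} and the posts of $F_i$ \emph{fresh}. The piece $S$ lies in one region of $\mathcal R_i$, so the stems of all its fresh posts lead to the same router.

Compute a fair flow $\nu$ in $G[S]$ with the following capacities. The arc from $\top$ to a node has the weight of the fresh posts there. The arc to $\bot$ has $1/(3\kappa\Lambda)$ times the weight of the old posts there. Cut $S$, obtaining $X$, $S^+$ and $S^-$. Apply Theorem~\ref{thm:pad} to $G[S^+]$, and drop the nodes whose ball is not inside their cluster.

Each cluster $K$ becomes a district. Its parent is the home of $S$, and it is associated with the region of $\mathcal R_i$ that contains $S$. Let $\partial K$ consist of the old posts and the posts of $X$ that sit in $K$. By Lemma~\ref{lem:cut}(b), $B_{i+1}\cup X$ fences $S^+$. A path of at most $h$ arcs from a kept node can leave $K$ only by leaving $S^+$. So $\partial K$ fences $K$.

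The new pieces are the intersections of $S^-$ and of these districts with the regions of $\mathcal R_{i-1}$. Let $B_i$ consist of $B_{i+1}$, $F_i$ and all the sets $X$. It fences the new pieces, by Lemma~\ref{lem:cut}(b) and Theorem~\ref{thm:levels}(a).

\hdr{Connecting the Posts} We give three kinds of posts an \emph{anchor} arc. For a post of $X$, it is the downhill arc of its edge. For a fresh post in $S^-$, it is the arc from $\top$. For an old post in $S^+$, it is the arc to $\bot$. All anchors are steep, because $1/4\le\tau\le3/4$. A post with an anchor can sample a $\nu$-random path through the anchor, and this path passes through the node where the post sits. It can use the path in two ways.
\begin{itemize}
\item Going \emph{forward}, it follows the path to its last node, picks a uniformly random old post there, and follows the uplink which that post had after step $i+1$. This leads to the router of the home of $S$.
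\item Going \emph{backward}, it follows the path to its first node, picks a uniformly random fresh post there, and follows its stem. This leads to the router of the new districts.
\end{itemize}
The walks are assigned as follows.
\begin{center}
\begin{tabular}{l|ccc}
 & old post & post of $X$ & fresh post\\ \hline
new uplink, in $S^-$ & previous uplink & forward & forward\\
outer walk, in $S^+$ & previous uplink & forward & none\\
inner walk, in $S^+$ & backward & backward & none\\
new uplink, in $S^+$ & backward & backward & stem
\end{tabular}
\end{center}

\hdr{Bounding the Load} Suppose that the posts anchored at each arc $a$ have weight at most $\gamma_a\nu_a$. Then their sampled paths put weight at most $\nu(P)\sum_{a\in P}\gamma_a$ on each path $P$. For the posts of $X$ we may take $\gamma_a=2\kappa\Delta_a$, by Lemma~\ref{lem:cut}(a), and these numbers sum to at most $2\kappa$ along any path. By Lemma~\ref{lem:fair}(ii), we may take $\gamma_a=2$ for the fresh posts and $\gamma_a=6\kappa\Lambda$ for the old posts. A path has only one arc from $\top$ and one arc to $\bot$.

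Hence the posts that go forward use at most $3\kappa\nu$ in total. Since $\nu$ is feasible, they deliver to each old post at most $1/\Lambda$ times its weight, and they put weight $\tO(1)$ on each edge along the way. So the first two rows of the table together have load at most $(1+1/\Lambda)\lambda_{i+1}+\tO(1)$.

The posts that go backward use at most $\tO(1)\cdot\nu$. They deliver to each fresh post at most $\tO(1)$ times its weight. So the last two rows have load $\tO(1)$, independently of $\lambda_{i+1}$. It follows that
\[
\lambda_i\le(1+1/\Lambda)\lambda_{i+1}+\tO(1),
\]
and so $\lambda_i=\tO(1)$ for all $i$. The inner and outer walks created in one step also have load $\tO(1)$. Each walk consists of at most $\Lambda$ segments of flow paths and one stem, so it is short.

\hdr{The Leaves} After step $0$, the pieces are single nodes. Make each piece $\{v\}$ a leaf below its home. Let $\partial\{v\}$ consist of the posts of $B_0$ at $v$, with their uplinks as outer walks. Each step takes $\tO(h)$ rounds, adds weight at most $\kappa$ to each arc beyond the posts of Theorem~\ref{thm:levels}, and drops each node with probability $O(\theta)$.
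\end{proof}

\subsection{Wrapping Up: From Districts to Routing Tables}\label{sec:tables}

Inside a router we use the scheme of Valiant and Brebner \cite{VB81}. A packet goes to a uniformly random hub and from there to its target. Each of the two legs follows the chords given by the binary expansion of its displacement modulo $N$.

\begin{lemma}\label{lem:valiant}
If each hub sends and receives at most $c$ units of traffic, then each chord carries at most $2c$ units in expectation.
\end{lemma}
\begin{proof}
The displacement of the first leg is uniform and independent of its start. The traffic on first legs is therefore largest when every hub sends exactly $c$. In that case, by rotational symmetry, the $N$ chords of length $2^j$ share at most $cN$ units equally. The second leg is handled in the same way, using its end.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first describe one copy.

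\hdr{Gateways} For each non-root district $K$, select each post of $\partial K$ independently with probability $p=\min(1,C\log n/h)$. A selected post samples and records its inner and outer walks. Together they form a \emph{gateway} between the router of $K$ (or the node $K$, for a leaf) and the router of its parent.

By Theorem~\ref{thm:districts}(c) and Chernoff bounds, w.h.p.\ the gateways have congestion $\tO(1)$, and each hub is an end of $\tO(1)$ gateways. Also, every $K$ with $|\partial K|\ge h$ has $g_K\ge|\partial K|/(2h)$ gateways. Using its spanning tree, $K$ computes $g_K$, numbers its gateways $1,\dots,g_K$, and broadcasts an identifier and a uniformly random offset $o_K\in\{1,\dots,n^3\}$.

\hdr{Directories} Suppose that gateway $j$ of $K$ ends at hub $x$ of a router with $N$ hubs. We store the entry $(K,j,x)$ at hub $o_K+j \bmod N$ of that router. The router contains $\tO(N)$ ends in total. Hence each district contributes $\tO(1)$ entries to any one hub, and the expected total at a hub is $\tO(1)$. The offsets are independent, so w.h.p.\ every hub stores $\tO(1)$ entries. By Lemma~\ref{lem:valiant} and Fact~\ref{fact:delay}, the entries are delivered in $\tO(h)$ rounds.

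\hdr{Labels and Tables} The label of $v$ records whether $v$ is kept, and lists the identifier, $g_K$ and $o_K$ for each district $K$ containing $v$. This takes $O(\log^2n)$ bits. The table of $v$ holds the pointers of all chords and gateways through $v$, the data and directory entries of its hubs, and the gateways of $\{v\}$. By Theorems~\ref{thm:levels}(c) and~\ref{thm:districts}(b), this takes $\tO(\deg v)$ bits.

\hdr{Forwarding} Let $s\ne t$ be kept. The packet follows the path from the leaf $\{s\}$ to the leaf $\{t\}$ in the tree of districts, which it reads off the two labels. Each edge of this path belongs to a district $K$ that contains exactly one of $s$ and $t$. Since $D\le h$ and $\partial K$ fences $K$, we have $|\partial K|\ge h$.

To cross that tree edge, the packet picks $j$ uniformly from $\{1,\dots,g_K\}$. Inside its current router it goes to hub $o_K+j\bmod N$, reads the entry $(K,j,x)$, and goes to $x$. It then follows the gateway. The first gateway needs no lookup, as it starts at $s$. The whole route uses $\tO(1)$ chords and gateways, so it is a short walk.

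\hdr{Congestion} Consider a demand between kept nodes, and an optimal routing of it on paths of at most $h$ hops. Let $d_K$ be the traffic with exactly one end in $K$. Read each of its paths starting from the end in $K$. The path carries at least $h$ posts of $\partial K$, and the edge of each post carries at most $\opt_h$ traffic. Therefore
\[
h\,d_K\le|\partial K|\cdot\opt_h .
\]
So each gateway carries expected traffic at most $d_K/g_K\le2\opt_h$. A hub is an end of $\tO(1)$ gateways and stores $\tO(1)$ entries, so it sends and receives $\tO(\opt_h)$ traffic inside its router. By Lemma~\ref{lem:valiant}, each chord carries $\tO(\opt_h)$. Chords and gateways have congestion $\tO(1)$, so each edge carries $\tO(\opt_h)$. The random events used here do not depend on the demand, so the bound holds for all demands at once.

\hdr{Combining the Copies} We now return to the original network and hop bound. For large $C$, a copy drops each node with probability at most $1/4$. With $O(\log n)$ copies, w.h.p.\ every pair is kept in some copy. If the pair is at distance at most $h$, then in that copy it lies in one of the initial clusters of Section~\ref{sec:parts}, together with all its paths of at most $h$ hops. A packet uses the first copy that keeps both of its ends. The copies multiply all bounds other than the hop bound by $O(\log n)$. The total time is $\tO(h+\beta)=\tO(h+n^{1/\log\log n})$.
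\end{proof}

\subsection{Optimization Problems}

\begin{proof}[Proof of Corollary~\ref{cor:opt}]
The set-up applies Theorem~\ref{thm:main} for every power of two $h\le n^{1/\log\log n}$. For larger $h$, tables are built in $\tO(h)$ rounds when they are needed. By Fact~\ref{fact:delay}, the tables for $h$ deliver, in $\tO(h)$ rounds, any set of packets that can be routed with congestion and path length at most $h$.

We first aggregate over each tree of a given forest in $G$, by tree contraction \cite{MR85}. We maintain a virtual forest in which neighbors know each other's labels. In each step, every vertex of degree $1$ or $2$ tosses a coin. It is eliminated if it gets heads and none of its neighbors does. An eliminated vertex passes its value to one neighbor. If it had two neighbors, they become adjacent and are told each other's labels. More than half of the vertices of a nontrivial tree have degree at most $2$, and each of them is eliminated with probability at least $1/8$. So w.h.p.\ every tree shrinks to one vertex in $O(\log n)$ steps. Reversing the steps distributes the aggregate.

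In each step, the virtual edges correspond to edge-disjoint paths of the forest with disjoint interiors. Take a shortcut of quality $\SQ(G)$ for these interiors, and add the first and last edge of each path. This connects the ends of all virtual edges with congestion and path length at most $\SQ(G)+2$. Hence a step takes $\tO(h)$ rounds whenever $h\ge2\SQ(G)+4$. We try $h=1,2,4,\dots$, each with its own time budget. After each attempt we check on a BFS tree, in $O(D)$ rounds, that all packets arrived and all trees were contracted. The total time is $\tO(\SQ(G))$.

Bor\r{u}vka's algorithm finds an MST, or a spanning tree of each part, with $O(\log n)$ such aggregations. This solves MST and part-wise aggregation. Every node of a part reaches the surviving vertex through $O(\log n)$ of the walks used by the contraction. So these walks form a shortcut of quality $\tO(\SQ(G))$.

Finally, exact minimum cut \cite{GZ22} and $(1+\varepsilon)$-approximate shortest paths \cite{RGHZL22} take $\tO(1)$ rounds in the Minor-Aggregation model. Each such round can be simulated in $\tO(q)$ CONGEST rounds whenever shortcuts of quality $q$ can be constructed in $q$ rounds \cite{ZGYHS22,GZ22}.
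\end{proof}

\subsection{Conclusion and Open Problems}

Every network has compact hop-constrained oblivious routing tables with polylogarithmic overhead, and it can compute them in $\tO(h)+n^{o(1)}$ rounds. With these tables, the universal lower bound of \cite{HWZ21} is matched up to polylogarithmic factors on every network.

The main open question is whether the set-up can be made polylogarithmic. Without this, we do not obtain universal optimality for a single instance on a fresh network with $\SQ(G)$ well below $n^{1/\log\log n}$. The additive term is forced only by the splicing step in Appendix~\ref{app:routers}. On expanders, removing it is the open problem of Ghaffari and Li \cite{GL18}. We have also made no attempt to reduce the exponents of the logarithms.

\begin{thebibliography}{99}\small
\bibitem{CS20} Y.-J. Chang and T. Saranurak. Deterministic distributed expander decomposition and routing with applications in distributed derandomization. FOCS 2020. arXiv:2007.14898.
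\bibitem{GKP98} J. Garay, S. Kutten and D. Peleg. A sublinear time distributed algorithm for minimum-weight spanning trees. \emph{SIAM J. Comput.}, 1998.
\bibitem{GH16} M. Ghaffari and B. Haeupler. Distributed algorithms for planar networks II: Low-congestion shortcuts, MST, and min-cut. SODA 2016.
\bibitem{GH21} M. Ghaffari and B. Haeupler. Low-congestion shortcuts for graphs excluding dense minors. PODC 2021.
\bibitem{GHZ21} M. Ghaffari, B. Haeupler and G. Zuzic. Hop-constrained oblivious routing. STOC 2021.
\bibitem{GKS17} M. Ghaffari, F. Kuhn and H.-H. Su. Distributed MST and routing in almost mixing time. PODC 2017.
\bibitem{GL18} M. Ghaffari and J. Li. New distributed algorithms in almost mixing time via transformations from parallel algorithms. DISC 2018.
\bibitem{GZ22} M. Ghaffari and G. Zuzic. Universally-optimal distributed exact min-cut. PODC 2022.
\bibitem{HHLRS24} B. Haeupler, D. E. Hershkowitz, J. Li, A. Roeyskoe and T. Saranurak. Low-step multi-commodity flow emulators. STOC 2024.
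\bibitem{HHS23} B. Haeupler, D. E. Hershkowitz and T. Saranurak. Maximum length-constrained flows and disjoint paths: Distributed, deterministic and fast. STOC 2023.
\bibitem{HHG25} B. Haeupler, J. H\"ubotter and M. Ghaffari. A cut-matching game for constant-hop expanders. arXiv:2211.11726.
\bibitem{HLZ18} B. Haeupler, J. Li and G. Zuzic. Minor excluded network families admit fast distributed algorithms. PODC 2018.
\bibitem{HRG22} B. Haeupler, H. R\"acke and M. Ghaffari. Hop-constrained expander decompositions, oblivious routing, and distributed universal optimality. STOC 2022.
\bibitem{HWZ21} B. Haeupler, D. Wajc and G. Zuzic. Universally-optimal distributed algorithms for known topologies. STOC 2021.
\bibitem{JS89} M. Jerrum and A. Sinclair. Approximating the permanent. \emph{SIAM J. Comput.}, 1989.
\bibitem{KKOV07} R. Khandekar, S. Khot, L. Orecchia and N. Vishnoi. On a cut-matching game for the sparsest cut problem. Technical report, UC Berkeley, 2007.
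\bibitem{KRV09} R. Khandekar, S. Rao and U. Vazirani. Graph partitioning using single commodity flows. \emph{J. ACM}, 2009.
\bibitem{LMR94} T. Leighton, B. Maggs and S. Rao. Packet routing and job-shop scheduling in $O(\text{congestion}+\text{dilation})$ steps. \emph{Combinatorica}, 1994.
\bibitem{LNPS23} J. Li, D. Nanongkai, D. Panigrahi and T. Saranurak. Near-linear time approximations for cut problems via fair cuts. SODA 2023.
\bibitem{LRW25} J. Li, S. Rao and D. Wang. Congestion-approximators from the bottom up. SODA 2025.
\bibitem{MPVX15} G. Miller, R. Peng, A. Vladu and S. C. Xu. Improved parallel algorithms for spanners and hopsets. SPAA 2015.
\bibitem{MPX13} G. Miller, R. Peng and S. C. Xu. Parallel graph decompositions using random shifts. SPAA 2013.
\bibitem{MR85} G. Miller and J. Reif. Parallel tree contraction and its application. FOCS 1985.
\bibitem{Nem04} A. Nemirovski. Prox-method with rate of convergence $O(1/t)$ for variational inequalities with Lipschitz continuous monotone operators and smooth convex-concave saddle point problems. \emph{SIAM J. Optim.}, 2004.
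\bibitem{Rac02} H. R\"acke. Minimizing congestion in general networks. FOCS 2002.
\bibitem{RS19} H. R\"acke and S. Schmid. Compact oblivious routing. ESA 2019.
\bibitem{RST14} H. R\"acke, C. Shah and H. T\"aubig. Computing cut-based hierarchical decompositions in almost linear time. SODA 2014.
\bibitem{RGHZL22} V. Rozho\v n, C. Grunau, B. Haeupler, G. Zuzic and J. Li. Undirected $(1+\varepsilon)$-shortest paths via minor-aggregates. STOC 2022.
\bibitem{She17} J. Sherman. Area-convexity, $\ell_\infty$ regularization, and undirected multicommodity flow. STOC 2017.
\bibitem{Trees26} Trees with benefits: Stochastic hop-constrained Ramsey-type embeddings with logarithmic expected distortion. arXiv:2612.11460, 2026.
\bibitem{VB81} L. Valiant and G. Brebner. Universal schemes for parallel communication. STOC 1981.
\bibitem{ZGYHS22} G. Zuzic, G. Goranci, M. Ye, B. Haeupler and X. Sun. Universally-optimal distributed shortest paths and transshipment via graph-based $\ell_1$-oblivious routing. SODA 2022.
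\end{thebibliography}

\appendix

\section{Computing Fair Flows}\label{app:fair}

We prove Lemma~\ref{lem:fair} in three steps. We define a regularized equilibrium that is fair arc by arc, compute it to high accuracy, and repair its small violations of flow conservation. Nodes without arcs get potential $0$ and are ignored.

\subsection{A Regularized Equilibrium}

Let $\eta=n^{-O(1)}$ be sufficiently small compared with $1/H$ and with all capacities. Let $Z$ be the box of all pairs $z=(f,y)$ with $f_a\in[\eta,u_a]$ and $y_v\in[0,1]$. Write $\inn_v(f)$ and $\out_v(f)$ for the flow into and out of $v$, and $d_v(f)$ for their sum. Sums over nodes exclude $\top$ and $\bot$. Define a map $g$ and a function $r$ by
\[
g_a(z)=\frac3{2H}-\Delta_a(y),\qquad g_v(z)=\out_v(f)-\inn_v(f),
\]
\[
r(z)=16\sum_a(f_a\ln f_a-f_a)+\frac12\sum_vd_v(f)\,y_v^2 .
\]
The linear part of $g$ is skew-symmetric, so $\langle g(z)-g(z'),z-z'\rangle=0$. The second derivative of $r$ in a direction $(\dot f,\dot y)$ is
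\[
\sum_a\Big(\frac{16\dot f_a^2}{f_a}+\sum_{v\in a}\big(2y_v\dot f_a\dot y_v+f_a\dot y_v^2\big)\Big)\ \ge\ \sum_a\Big(\frac{12\dot f_a^2}{f_a}+\frac12\sum_{v\in a}f_a\dot y_v^2\Big).
\]
Thus $r$ is $n^{-O(1)}$-strongly convex on $Z$. Let $R(w,z)=r(w)-r(z)-\langle\nabla r(z),w-z\rangle\ge0$ be its Bregman divergence. It is bounded by $n^{O(1)}$ and is $n^{O(1)}$-Lipschitz on $Z\times Z$.

On $Z$ we have $|\partial r/\partial f_a|=O(\log n)$. Choose $\mu=\Theta(1/(H\log n))$ so that $\mu\,|\partial r/\partial f_a|\le1/(4H)$ and $\mu\le1/(40H)$. By Brouwer's theorem there is a point $z^*=(f^*,y^*)\in Z$ with
\begin{equation}\label{eq:star}
\langle g(z^*)+\mu\nabla r(z^*),\,w-z^*\rangle\ge0\qquad\text{for all }w\in Z .
\end{equation}
Since $Z$ is a box, this holds in each coordinate separately. For an arc it gives
\begin{equation}\label{eq:arcs}
\Delta_a(y^*)>\frac7{4H}\ \Rightarrow\ f^*_a=u_a,\qquad\qquad \Delta_a(y^*)<\frac5{4H}\ \Rightarrow\ f^*_a=\eta .
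\end{equation}
For a node with $0<y^*_v<1$, it gives $\inn_v-\out_v=\mu d_vy^*_v$. If $y^*_v=1$, it gives $\out_v\le\inn_v$, and all entering arcs carry $\eta$ by \eqref{eq:arcs}. If $y^*_v=0$, it gives $\inn_v\le\out_v$, and all leaving arcs carry $\eta$. In every case,
\begin{equation}\label{eq:nodes}
|\out_v(f^*)-\inn_v(f^*)|\le\mu\,d_v(f^*)+n\eta .
\end{equation}

\subsection{Computing the Equilibrium}

From a point $z=(f,y)\in Z$ we move to a point $z^+=(f^+,y^+)\in Z$ such that
\begin{equation}\label{eq:step}
\langle g(z^+)+(1+\mu)\nabla r(z^+)-\nabla r(z),\,w-z^+\rangle\ge0\qquad\text{for all }w\in Z .
\end{equation}
Add \eqref{eq:step} at $w=z^*$ to \eqref{eq:star} at $w=z^+$. The terms involving $g$ cancel, which leaves
\[
\mu\big(R(z^*,z^+)+R(z^+,z^*)\big)\le\langle\nabla r(z^+)-\nabla r(z),z^*-z^+\rangle=R(z^*,z)-R(z^*,z^+)-R(z^+,z).
\]
Hence $R(z^*,z^+)\le R(z^*,z)/(1+\mu)$.

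It remains to solve \eqref{eq:step} locally. Let $\mathrm{clip}$ denote projection onto the allowed interval. Condition \eqref{eq:step} holds if
\begin{align*}
\ln f^+_a&=\mathrm{clip}\bigg(\frac{\frac{\partial r}{\partial f_a}(z)-\frac3{2H}+\Delta_a(y^+)}{16(1+\mu)}-\frac1{32}\sum_{v\in a}(y^+_v)^2\bigg),\\
y^+_v&=\mathrm{clip}\bigg(\frac{d_v(f)\,y_v+\inn_v(f^+)-\out_v(f^+)}{(1+\mu)\,d_v(f^+)}\bigg).
\end{align*}
We use the maximum norm. The first line is a $\frac14$-Lipschitz map from $y^+$ to $\ln f^+$, because its derivative in each of the at most two potentials is at most $\frac18$ in absolute value.

The second line is a $2$-Lipschitz map from $\ln f^+$ to $y^+$. To see this, move $\ln f^+$ at unit speed. Then $\inn_v-\out_v$ and $d_v$ each change at rate at most $d_v$. So the quotient $q$ changes at rate at most $1+|q|$. This is at most $2$ wherever $q$ is not clipped.

The composition of the two maps is therefore a $\frac12$-contraction on potentials. Its fixed point gives $z^+$. One application takes one round, in which neighbors exchange their tentative potentials and both ends of each arc compute the same tentative flow. With $O(\log n)$ applications and potentials rounded to $O(\log n)$ bits, we find $z^+$ to any desired accuracy $\xi=n^{-O(1)}$. This error increases $R(z^*,\cdot)$ by at most $n^{O(1)}\xi$ per step.

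Start anywhere in $Z$, and take $\xi$ small enough. By strong convexity, after $O(\mu^{-1}\log n)$ steps we have a point $(f,y)$ within $\eta$ of $z^*$ in every coordinate. This takes $O(H\log^3n)$ rounds. We output $y$ as the potential.

\subsection{Finalizing the Proof}

Set $f'_a=f_a$ if $\Delta_a(y)\ge1/H$, and $f'_a=0$ otherwise. By \eqref{eq:arcs}, we have $|f'_a-f^*_a|\le\eta$ on all arcs, and $f'_a\ge u_a-\eta$ on steep arcs. Let $m_v=\max(\inn_v(f'),\out_v(f'))$. A node has at most $2n$ arcs, so \eqref{eq:nodes} gives
\[
|\out_v(f')-\inn_v(f')|\le2\mu m_v+6n\eta .
\]

Give each $\top$--$\bot$ path in the support of $f'$ the value $\prod_af'_a/\prod_vm_v$, where the products are over its arcs and its inner nodes. Let $\nu$ be the sum of these path flows. Then $\nu$ is conserved exactly and satisfies (i). For $a=(v,w)$ we have $\nu_a=p^-_v\,f'_a\,p^+_w$, where $p^+_w$ is the probability that the following walk from $w$ reaches $\bot$. At a node $x$, the walk takes a leaving arc $a'$ with probability $f'_{a'}/m_x$, and otherwise it dies. The probability $p^-_v$ of reaching $\top$ backward is defined in the same way. In particular $\nu_a\le f'_a\le u_a$.

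Let $a$ be steep, and start the forward walk on $a$. By induction along the acyclic support, the walk uses an arc $a'$ with probability at most $f'_{a'}/f'_a$. So it visits a node $x$ with probability at most $m_x/f'_a$. On such a visit it dies with probability at most $2\mu+6n\eta/m_x$. The walk visits at most $H$ nodes, so it dies with probability at most
\[
2\mu H+6n^2\eta/f'_a\le1/10 .
\]
The same bound holds backward. Thus $\nu_a\ge0.81(u_a-\eta)\ge u_a/2$, which is (ii).

The numbers $p^\pm$ satisfy recurrences of depth at most $H$ that involve only sums and products of nonnegative terms. They are computed in $O(H)$ rounds, to relative error $n^{-c}$, with floating-point numbers of $O(\log n)$ bits. This proves Lemma~\ref{lem:fair}.\qed

\section{Embedding the Routers}\label{app:routers}

We prove Lemma~\ref{lem:routers}. The idea is that each hub has $\beta$ walks to choose from. This lets a packet correct $\log b$ bits of its address at the cost of doubling its length, and $O(\log\log n)$ such corrections suffice.

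\subsection{Forming the Clusters}

Subdivide every edge of $W$, and attach $\beta$ new leaves, called \emph{ports}, to every hub. Call this simple graph $\hat W$, and let $M=2T+1$. Hubs have degree at most $M\beta$, and every edge has exactly one end at a hub. By Fact~\ref{fact:delay}, a round on $\hat W$ is simulated in $\tO(h+\beta)$ rounds. Apply Theorem~\ref{thm:cs} to $\hat W$ with parameter $\epsilon'=\epsilon/(5M^2)$. It removes at most $\epsilon'M\beta N$ edges.

Call a hub \emph{weak} if it loses more than half of its ports. There are at most $2\epsilon'MN$ weak hubs. In each component in which at least half of the hubs are not weak, these hubs form one cluster. Each remaining hub is a cluster by itself, and there are at most $4\epsilon'MN$ of them. So the number of edges of $W$ between different clusters is at most
\[
\epsilon'M\beta N+4\epsilon'MN\cdot M\beta\le\epsilon\beta N .
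\]
The components have diameter $\tO(1)$ in $\hat W$. Using BFS trees in them, each cluster numbers its hubs and learns its size. It takes the smallest original index of its hubs as its name. All clusters with more than one hub now proceed in parallel.

\subsection{Scattering Packets}

Suppose that each hub of a cluster holds $\tO(\beta)$ packets. We send them to hubs of the cluster that are independent and uniform, up to total variation distance $n^{-c}$.

Each hub of the cluster marks exactly $\beta/2$ of its remaining ports and spreads its packets evenly over them. Each packet performs a lazy random walk in the component, in epochs of one mixing time. It stops the first time that an epoch ends at a marked port, and then moves to the hub of that port.

If the component has $k$ hubs, then its volume is at most $2M\beta k$ and it has at least $\beta k/4$ marked ports. So the marked ports have stationary measure at least $1/(8M)$, and w.h.p.\ $\tO(1)$ epochs suffice. We abort any walk that needs more. All marked ports have degree one, so the final hub is uniform up to the mixing error.

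Initially each vertex holds at most $\tO(1)$ times its degree in packets. The lazy walk preserves this bound in expectation, so each edge of $\hat W$ is crossed $\tO(1)$ times in expectation. In $G$, the scattered walks are therefore short. By Fact~\ref{fact:delay}, they have congestion $\tO(\beta)$ and take $\tO(h+\beta)$ rounds.

\subsection{Splicing the Walks}

The cluster is the only \emph{block} of depth $0$. Split each block $B$ into $\min(b,|B|)$ intervals whose sizes differ by at most one; these are its children. A child $B'$ satisfies $|B'|/|B|\ge1/(2b)$. At depth $L=\lceil2\log\log n\rceil$ all blocks are single hubs, because $b^L\ge n^2$.

A \emph{request of depth $j$} is a set of packets, each with a target block of depth $j$. With $k_j=5^{L-j}\beta$, we require that each hub holds at most $k_j$ packets and that each block $B$ is the target of at most $k_j|B|$ packets. Note that $k_0=\tO(\beta)$.

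We show by induction on $j$ how to deliver the packets of such a request to independent uniform hubs of their target blocks, up to total variation distance $n^{-c}(j+1)$. Scattering is invoked once. The walk of each packet is made of at most $2^j$ scattered walks, and no scattered walk is used twice. For $j=0$ this is scattering itself.

Given a request of depth $j+1$, write $k=k_{j+1}$. Replace each target by its parent. Let each hub also create $4k$ \emph{probes}, whose target is its own block of depth $j$. The result is a request of depth $j$, which we serve by induction. Each probe then reports back along its walk where it landed.

Fix a hub $x$ in a block $B$ of depth $j$ and a child $B'$ of $B$, and let $\pi=|B'|/|B|$. In expectation, at most $k\pi$ packets with target $B'$ have arrived at $x$, while $4k\pi$ probes of $x$ have landed in $B'$. We have $k\pi\ge\beta/(2b)\ge\log^2n$. So w.h.p.\ the first number is at most $2k\pi$ and the second is at least $2k\pi$. Each of these packets then continues along the walk of a different one of these probes.

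The probes are assigned using only the positions of the packets and the child blocks in which the probes landed. Given this information, the probes are independent and uniform within those child blocks. So the packets are too, which completes the induction. All walks are short, since $2^L=\tO(1)$. Their congestion is at most that of the scattered walks, so each of the $L$ stages takes $\tO(h+\beta)$ rounds.

\subsection{Finalizing the Proof}

Let the cluster have $N'$ hubs. For each $j$ with $2^j<N'$, let every hub $x$ send $\beta$ packets to hub $x+2^j\bmod N'$. This is a request of depth $L$. We obtain $\beta$ short walks for each required chord, with total congestion $\tO(\beta)$ over all clusters and all $j$. For each chord, keep one of its $\beta$ walks uniformly at random. Each edge is then traversed $\tO(1)$ times in expectation, so by Fact~\ref{fact:delay} the chords have congestion $\tO(1)$ w.h.p. This proves Lemma~\ref{lem:routers}.\qed

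\end{document}
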